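\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ehz}{c_{\mathrm{EHZ}}}

\begin{document}

\begin{center}
\textbf{\large Reeb chords and the relative Gromov width of convex bodies}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $K\subset\R^{2n}$ be a convex body and $L$ an affine Lagrangian subspace meeting its interior. We show that the Gromov width of $K$ relative to $L$ is determined, up to a factor $10$, by the least action of a Reeb chord on $\partial K$ with ends on $L$. The factor does not depend on the dimension, and no symmetry is assumed. We deduce that any two normalized capacities of an arbitrary convex body differ by a factor $O(n)$, where Viterbo's bound was $4n^2$. For bodies invariant under an anti-symplectic reflection, the Gromov width and the Ekeland--Hofer--Zehnder capacity differ by a factor at most $10$. We also answer a question of Bro\'ci\'c on balls in disc cotangent bundles.
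\end{abstract}

\section{Introduction}

Let $L$ be a Lagrangian submanifold of a symplectic manifold $M^{2n}$. A symplectic embedding $e:B^{2n}(r)\to M$ is \emph{relative to} $L$ if $e^{-1}(L)=B^n(r)\times\{0\}$. The supremum of $\pi r^2$ over such embeddings is the relative Gromov width $Gr(L;M)$ of Barraud and Cornea \cite{BaC07}. Upper bounds for it come from holomorphic curves or from Hamiltonian dynamics. Lower bounds require constructions, which have mostly been found one domain at a time. For instance, Bro\'ci\'c \cite{Br23} constructs an optimal ball in the Lagrangian bi-disc and uses it to recover a Riemannian metric from relative embeddings.

We give a construction that works in every convex body. Throughout, $\R^{2n}=\R^n_q\times\R^n_p$ carries the form $\omega=\sum dq_i\wedge dp_i$. A convex body $K$ is a compact convex set with non-empty interior, and embeddings into $K$ take values in $\Int K$. For $z\in\R^{2n}$ and an absolutely continuous path $\gamma:[0,1]\to\R^{2n}$ put
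\[
h_K(z)=\max_{u\in K}\omega(u,z),\qquad
\ell_K(\gamma)=\int_0^1h_K(\dot\gamma)\,dt,\qquad
A(\gamma)=\frac12\int_0^1\omega(\gamma-\gamma(0),\dot\gamma)\,dt .
\]
Thus $A(\gamma)$ is the symplectic area enclosed by $\gamma$ and the segment joining its ends.

\begin{definition}\label{DefTau}
Let $L$ be an affine Lagrangian subspace meeting $\Int K$. Translate the pair so that $0\in L\cap\Int K$, and set
\[
\tau(K,L)=\inf\left\{\frac{\ell_K(\gamma)^2}{4|A(\gamma)|}\ \Big|\ \gamma(0),\gamma(1)\in L,\ A(\gamma)\neq0\right\}.
\]
\end{definition}

This number is positive. It does not depend on the choice of the origin, because $L$ is Lagrangian. If $\partial K$ is smooth and positively curved, then $\tau(K,L)$ is the least action of a \emph{Reeb chord}, that is, of a characteristic arc on $\partial K$ with both ends on $L$ (Lemma \ref{Chord}). Our main result says that a short chord is, up to an absolute constant, the only obstruction to a large relative ball.

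\begin{theorem}\label{Main}
For every $n\geq1$, every convex body $K\subset\R^{2n}$ and every affine Lagrangian subspace $L$ meeting $\Int K$,
\[
\tfrac15\,\tau(K,L)\leq Gr(L;K)\leq 2\,\tau(K,L).
\]
\end{theorem}

The theorem is proved in Section \ref{ProofMain}. The upper bound follows from the work of Lisi--Rieser \cite{LR20} and Jin--Lu \cite{JL23}, and the new part is the lower bound. For it, we regard $L$ as a cotangent fiber and put $T=K\cap L$. The absence of short chords gives a linear isoperimetric inequality for loops in a symmetric neighborhood of the origin in the base, of size polar to $T$. By a Hamilton--Jacobi argument, $K$ then contains a Lagrangian graph over this neighborhood. Adding $T$ to the graph, we find a sheared Lagrangian product inside $2K$. Finally, we embed a ball in the product by a K\"ahler construction. The slice $T$ need not contain a large symmetric subset, so the ball has to grow into $T$ in a one-sided way.

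\begin{remark}
\begin{itemize}
\item[(i)] The upper bound is attained. For the bi-disc $K=\{|q|\leq a,\ |p|\leq b\}$ and $L=\{p=0\}$, three sides of a rectangle give $\tau\leq2ab$, while $Gr(L;K)\geq4ab$ by \cite[Corollary 1.4]{Br23}.
\item[(ii)] The upper bound is not always an equality; see Remark \ref{Pentagon}. We do not expect the constant $\frac15$ to be optimal.
\end{itemize}
\end{remark}

\subsection{Other results}

The two steps of the construction are the following propositions. We write $L_0=\{q=0\}$. For a convex body $T\subset\R^n$ with $0\in\Int T$, we write
\[
S_T=\{q\in\R^n\mid |\langle q,p\rangle|\leq1\text{ for all }p\in T\}.
\]

\begin{proposition}\label{Product}
$Gr(L_0;S_T\times T)\geq2$.
\end{proposition}

\begin{proposition}\label{Section}
Let $0\in\Int K$, $T=\{p\mid(0,p)\in K\}$ and $0<\delta<\frac25\tau(K,L_0)$. There is a smooth function $f$ on $\Int(\delta S_T)$ such that $(q,\nabla f(q))\in K$ for all $q$.
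\end{proposition}

For symmetric $T$ the set $S_T\times T$ is a polar product, and its Gromov width was recently shown to be $4$ in \cite{OAI26}. The scheme of our proof of Proposition \ref{Product} is borrowed from that work: one composes linear forms with a high power of a planar conformal map, and integrates the resulting area form vertically. We use a different planar domain, for which the vertical integral has one sign, and we keep track of the real structure. No result of \cite{OAI26} is used.

Theorem \ref{Main} has consequences for ordinary capacities. Let $Gr(K)$, $\ehz(K)$ and $c_Z(K)$ be the Gromov width, the Ekeland--Hofer--Zehnder capacity and the cylindrical capacity. Every normalized capacity lies between $Gr$ and $c_Z$. The strong Viterbo conjecture asserted that $Gr=c_Z$ on convex bodies, and it was disproved by Haim-Kislev and Ostrover \cite{HKO26}. What remains is the following problem, stated as Question 1.3 in \cite{GO16}.

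\begin{question}\label{Q}
Is there an absolute constant $C$ such that $c_Z(K)\leq C\,Gr(K)$ for all convex bodies $K$ in all dimensions?
\end{question}

Dimension-free comparisons are known between capacities and volume \cite{AAMO08}, and between $\ehz$ and $c_Z$ for centrally symmetric bodies \cite{GO16}. Neither gives a lower bound on $Gr$. For general convex bodies, the best estimate in the literature that we know of is Viterbo's $c_Z\leq4n^2\,Gr$ from \cite{Vi00}. We make the dependence linear.

\begin{theorem}\label{Linear}
Every convex body $K\subset\R^{2n}$ satisfies
\[
\ehz(K)\leq5(n+1)\,Gr(K),\qquad c_Z(K)\leq40(2n+1)\,Gr(K).
\]
\end{theorem}

The proof is in Section \ref{ProofLinear}. We do not settle Question \ref{Q}. The dependence on $n$ in Theorem \ref{Linear} enters only through the choice of $L$. When the body comes with a good Lagrangian, the comparison with $\ehz$ is dimension-free.

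\begin{corollary}\label{Real}
Let $K$ be a convex body and $L$ a linear Lagrangian subspace.
\begin{itemize}
\item[(i)] If $L$ is the fixed set of a linear anti-symplectic involution $\sigma$ with $\sigma K=K$, then $\ehz(K)\leq2\tau(K,L)\leq10\,Gr(L;K)$.
\item[(ii)] If $0\in\Int K$ and the image $Q$ of $K$ in $\R^{2n}/L$ satisfies $-Q\subset\beta Q$, then $\ehz(K)\leq5(1+\beta)^2\,Gr(L;K)$.
\end{itemize}
Since $Gr(L;K)\leq Gr(K)\leq\ehz(K)$, these three invariants are comparable in both cases.
\end{corollary}

\begin{proof}
We use Clarke's formula \eqref{Clarke}. Let $\gamma$ be a path with ends on $L$.

(i) The midpoint of $u\in\Int K$ and $\sigma u$ lies on $L$, so we may assume $0\in\Int K$. We have $h_K(-\sigma z)=h_K(z)$. Hence $\gamma$ followed by $t\mapsto\sigma\gamma(1-t)$ is a loop of length $2\ell_K(\gamma)$ and area $2A(\gamma)$. This gives $\ehz(K)\leq2\tau(K,L)$.

(ii) For $z\in L$ the functional $\omega(\cdot,z)$ descends to $\R^{2n}/L$, so $h_K(-z)\leq\beta h_K(z)$. Closing $\gamma$ by a segment gives a loop of length at most $(1+\beta)\ell_K(\gamma)$ and area $A(\gamma)$. This gives $\ehz(K)\leq(1+\beta)^2\tau(K,L)$.

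In both cases Theorem \ref{Main} concludes the proof.
\end{proof}

\begin{remark}\label{Pentagon}
Part (i) covers the convex energy sublevels of all Hamiltonians that are even in $p$. It also covers the counterexample $K$ of \cite{HKO26}, the product of a regular pentagon with its rotation by a right angle. Indeed, if $\rho$ is a reflection of the first pentagon, then $\sigma(q,p)=(\rho q,-\rho p)$ preserves $K$. For this body
\[
Gr(L;K)\leq\sqrt{2\operatorname{vol}K}<\ehz(K)\leq2\tau(K,L).
\]
\end{remark}

We now return to cotangent bundles. Let $(N,g)$ be a closed Riemannian manifold and $x\in N$. Consider balls in $D^*(N\setminus\{x\})$ relative to the zero section. By \cite[Corollary 1.3]{Br23}, such a ball has capacity at most $4\operatorname{diam}(N)$ provided that its imaginary part is the preimage of a fiber. In \cite[Remark 2.1]{Br23} it is asked whether this proviso can be dropped. For $n\geq17$ it cannot.

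\begin{corollary}\label{Sphere}
For $n\geq2$ and $\epsilon>0$ there are a Riemannian metric on $N=S^n$ and a point $x\in N$ such that
\[
Gr\big(N\setminus\{x\};D^*(N\setminus\{x\})\big)\geq(\sqrt n-\epsilon)\operatorname{diam}(N).
\]
\end{corollary}

\begin{proof}
Let $\Delta\subset\R^n$ be a regular simplex with center $0$ and inradius $1$. Its $n+1$ vertices satisfy $\sum_i\langle v_i,q\rangle^2=n(n+1)|q|^2$, so $\sqrt n\,S_\Delta$ lies in the closed unit ball. Apply Proposition \ref{Product} and the symplectic map $(q,p)\mapsto(p,-q)$. It follows that $\Delta\times\{|p|\leq1\}$ has width at least $2\sqrt n$ relative to $\{p=0\}$.

Write $N=\R^n\cup\{x\}$ and fix $\eta>0$. Choose a metric that is Euclidean on $\Delta$, at most Euclidean on $\R^n$, and a very small multiple of the round metric outside $(1+\eta)\Delta$. Each point of $(1+\eta)\Delta$ is within distance $1+\eta$ of the boundary of that simplex, so we can arrange $\operatorname{diam}(N)\leq2+3\eta$. Since $D^*(N\setminus\{x\})$ contains $\Delta\times\{|p|<1\}$, it suffices to take $\eta$ small.
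\end{proof}

\subsection{Structure of the paper}

Section \ref{RelGr} recalls earlier work on the relative Gromov width, including the results behind the upper bound. In Section \ref{Dual} we identify $\tau(K,L)$ with the least action of a chord. Section \ref{Kahler} produces relative balls from holomorphic maps with a zero of high order. Propositions \ref{Product} and \ref{Section} are proved in Sections \ref{ProofProduct} and \ref{ProofSection}, and they are combined in Section \ref{ProofMain}. In Section \ref{ProofLinear} we choose a Lagrangian by Helly's theorem and prove Theorem \ref{Linear}.

\section{Preliminaries}

\subsection{Relative Gromov width}\label{RelGr}

Most work on $Gr(L;M)$ concerns upper bounds for closed displaceable Lagrangians. The width is finite in the monotone case \cite{BC09}, and for orientable Lagrangians that admit a metric of non-positive curvature \cite{BM14}. It can be infinite in general \cite{DR15}. For Lagrangians that reach the boundary of a domain, Lisi and Rieser introduced a relative Hofer--Zehnder capacity $c_{LR}$, and Jin and Lu computed it for convex domains. We need the Lagrangian case of their results.

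\begin{thm}[\cite{LR20,JL23}]\label{LRJL}
The invariant $c_{LR}(M,L)$ has the following properties.
\begin{itemize}
\item[(i)] If $e:M\to M'$ is a symplectic embedding of codimension zero with $e^{-1}(L')=L$, then $c_{LR}(M,L)\leq c_{LR}(M',L')$.
\item[(ii)] $c_{LR}(B^{2n}(r),B^n(r)\times\{0\})=\pi r^2/2$.
\item[(iii)] If $K$ is a convex body with smooth boundary, $0\in\Int K$ and $L=\R^n\times\{0\}$, then $c_{LR}(\Int K,L\cap\Int K)$ is the least action of a Reeb chord on $\partial K$ with ends on $L$.
\end{itemize}
\end{thm}

Both $Gr(L;K)$ and $\tau(K,L)$ are invariant under affine symplectic maps of the pair and monotone in $K$. They are homogeneous of degree two under dilations centered on $L$. Moreover, the map $(q,p)\mapsto(aq,bp)$ with $a,b>0$ multiplies $Gr(L_0;\cdot)$ by $ab$.

\subsection{The dual action principle}\label{Dual}

Clarke's principle \cite{Cl79} (see also \cite{AAO08}) states that
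\begin{equation}\label{Clarke}
\ehz(K)=\inf\left\{\frac{\ell_K(\gamma)^2}{4|A(\gamma)|}\ \Big|\ \gamma(0)=\gamma(1),\ A(\gamma)\neq0\right\}.
\end{equation}
The absolute value in \eqref{Clarke} and in Definition \ref{DefTau} is harmless. Indeed, the path $t\mapsto-\gamma(1-t)$ has the same length $\ell_K$ and the same displacement as $\gamma$, and the opposite area. The version of the principle for chords appears in \cite{JL23}. We include the argument in our normalization.

\begin{lemma}\label{Chord}
If $\partial K$ is smooth and positively curved, then $\tau=\tau(K,L)$ is the least action $|A(u)|$ of a Reeb chord $u$ with ends on $L$.
\end{lemma}

\begin{proof}
Assume $0\in L\cap\Int K$. A suitably oriented chord $u$ satisfies $h_K(\dot u)=\omega(u,\dot u)$. Hence $\ell_K(u)=2A(u)$ and $\tau\leq A(u)$.

Conversely, minimize $\int_0^1h_K(\dot\gamma)^2dt$ over $W^{1,2}$ paths with $\gamma(0)=0$, $\gamma(1)\in L$ and $A(\gamma)=1$. The functional is coercive and weakly lower semicontinuous, and $A$ is weakly continuous, so a minimizer $\gamma$ exists. By the Cauchy--Schwarz inequality and reparametrization, the minimum is $4\tau$ and $h_K(\dot\gamma)=2\sqrt\tau$ almost everywhere. Let $u(t)\in\partial K$ be the point where $\omega(\cdot,\dot\gamma(t))$ is maximal. The Euler--Lagrange equation says that for some $\nu\in\R$
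\[
\int_0^1\omega(u-\nu\gamma,\dot\zeta)\,dt=0\qquad\text{whenever }\zeta(0)=0,\ \zeta(1)\in L .
\]
So $u-\nu\gamma$ is a constant vector that is $\omega$-orthogonal to $L$, and therefore lies in $L$. Taking $\zeta=\gamma$ gives $\nu=\sqrt\tau$. Thus $u$ is a chord of action $\nu^2A(\gamma)=\tau$.
\end{proof}

\subsection{Balls in K\"ahler domains}\label{Kahler}

Write $z=x+iy\in\C^n$ and $\iota(z)=-\bar z$. Normalize $d^c$ so that $dd^c|z|^2=\sum dx_i\wedge dy_i$. The next lemma is an equivariant form of the familiar passage from logarithmic poles to symplectic balls; compare \cite{MP94,OAI26}.

\begin{lemma}\label{Ball}
Let $U\subset\C^n$ be an $\iota$-invariant open neighborhood of $0$. Let $F:U\to\C^m$ be holomorphic, with $|F|\circ\iota=|F|$, $F^{-1}(0)=\{0\}$ and $F(z)=O(|z|^k)$ at $0$. Assume that $\{|F|\leq a\}$ is compact for every $a<1$. Equip $\Omega=\{|F|<1\}$ with $\omega_F=dd^c(|z|^2+|F|^2)$. Then
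\[
Gr(\{x=0\};\Omega)\geq\pi k .
\]
\end{lemma}

\begin{proof}
Let $r^2<k$, and choose $a<a'<1$ and $\kappa$ with $r^2<\kappa<ak$. Take a smooth, increasing, convex function $\chi$ with $\chi'=a$ near $-\infty$ and $\chi(t)=e^t$ for $t\geq\log a'$. The function $u=\chi(\log|F|^2)$ is smooth and plurisubharmonic on $\Omega\setminus\{0\}$. It equals $|F|^2$ outside a compact subset of $\Omega$, and near $0$ it satisfies $u\leq ak\log|z|^2+O(1)$.

Take a smooth, increasing, convex function $\vartheta$ such that $\vartheta(t)-e^t$ is constant for $t\leq\log r^2$ and $\vartheta(t)=\kappa t$ for large $t$. Then $\vartheta(t)\geq\kappa t$ everywhere. The function
\[
v_\epsilon(z)=\vartheta\big(\log(|z|^2/\epsilon^2)\big)+\kappa\log\epsilon^2-M
\]
is smooth and plurisubharmonic on $\C^n$. It satisfies $v_\epsilon\geq\kappa\log|z|^2-M$, with equality when $|z|/\epsilon$ is large.

Fix a ball $\{|z|\leq\rho\}\subset\Omega$. Choose $M$ so that $\kappa\log|z|^2-M<u-1$ near $|z|=\rho$. Since $\kappa<ak$, there is $\rho'<\rho$ with $\kappa\log|z|^2-M>u+1$ for $0<|z|\leq\rho'$. For small $\epsilon$, let $\tilde u$ be the regularized maximum \cite[Lemma I.5.18]{De12} of $u$ and $v_\epsilon$ on $\{|z|\leq\rho\}$, and let $\tilde u=u$ elsewhere. Then $\tilde u$ is smooth, plurisubharmonic and $\iota$-invariant on $\Omega$, and $\tilde u=v_\epsilon$ on $\{|z|\leq\rho'\}$.

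For small $\epsilon$, the K\"ahler form $\omega'=dd^c(|z|^2+\tilde u)$ equals $(1+\epsilon^{-2})\,dd^c|z|^2$ on $\{|z|<\epsilon r\}$. Hence $z\mapsto iz/\sqrt{1+\epsilon^{-2}}$ embeds $B^{2n}(r)$ into $(\Omega,\omega')$ relative to $\{x=0\}$.

The forms $\omega_s=(1-s)\omega_F+s\omega'$, $s\in[0,1]$, are K\"ahler. Their difference is $\omega'-\omega_F=d\alpha$, where $\alpha=d^c(\tilde u-|F|^2)$ has compact support in $\Omega$. Since $\iota^*\alpha=-\alpha$ and $\iota^*\omega_s=-\omega_s$, the Moser vector field is $\iota$-invariant. Its flow identifies $\omega'$ with $\omega_F$ and preserves the fixed set $\{x=0\}$ of $\iota$.
\end{proof}

\section{Proofs}

\subsection{Existence of a ball in a Lagrangian product}\label{ProofProduct}

Write $\zeta=\xi+i\eta$, and consider
\[
D=\{\,|\xi|<\pi/2,\ e^\eta<2\cos\xi\,\}\subset\C,\qquad g(\zeta)=e^{-i\zeta}-1 .
\]
The function $g$ maps $D$ biholomorphically onto the unit disc, with $g(0)=0$ and $g(-\bar\zeta)=\overline{g(\zeta)}$. With $R_\xi(t)=1-t(2\cos\xi-t)$ we have $|g(\zeta)|^2=R_\xi(e^\eta)$ and $|g'(\zeta)|=e^\eta$. For an integer $k\geq2$ define a smooth function on $D$ by
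\[
P_k(\zeta)=k^2\int_0^{e^\eta}R_\xi(t)^{k-1}\,t\,dt .
\]
It is positive and increasing in $\eta$. Its derivative is $\partial_\eta P_k=|(g^k)'|^2$, so
\begin{equation}\label{Area}
d\xi\wedge dP_k=dd^c|g^k|^2 .
\end{equation}

\begin{lemma}\label{Estimate}
For $c_0,\epsilon\in(0,1)$ there is a constant $C$, independent of $k$, such that
\[
0<P_k(\zeta)\leq\frac{k}{1-\epsilon}\,|g(\zeta)|^{2k}+C\qquad\text{for all }\zeta\in D\text{ with }\cos\xi\geq c_0 .
\]
\end{lemma}

\begin{proof}
Put $c=\cos\xi$. The interval of integration lies in $[0,2c]$, where $0\leq R_\xi\leq1$. We split it into at most three parts.

On $[0,c]$ we have $R_\xi(t)\leq1-ct\leq e^{-ct}$. This part contributes at most $k^2/((k-1)c)^2\leq4/c_0^2$.

On $[c,(2-\epsilon)c]$ we have $R_\xi(t)\leq1-\epsilon c_0^2$. This part contributes at most $2k^2(1-\epsilon c_0^2)^{k-1}$, which is bounded in $k$.

On $[(2-\epsilon)c,2c]$ we have $R_\xi'(t)=2(t-c)\geq(1-\epsilon)t$. This part contributes at most $kR_\xi(e^\eta)^k/(1-\epsilon)$.
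\end{proof}

\begin{proof}[Proof of Proposition \ref{Product}]
If $T'\subset T\subset(1+\epsilon)T'$, then $S_{T'}\times T'\subset(1+\epsilon)S_T\times T$. So we may assume that $T$ is a polytope, with vertices $b_1,\dots,b_m$. For $z=x+iy\in\C^n$ put
\[
\zeta_j=\xi_j+i\eta_j=\langle b_j,x\rangle+i\langle b_j,y\rangle,\qquad
U=\{z\mid\zeta_j\in D\text{ for all }j\}.
\]
On $U$ we have $\langle b_j,y\rangle<\log2$ for all $j$. Since $0\in\Int T$, it follows that $y$ is bounded on $U$. Hence there are constants $c_0,C'>0$, independent of $k$, such that
\begin{equation}\label{Bounded}
\cos\xi_j>e^{\eta_j}/2\geq c_0\quad\text{and}\quad y\in C'T\qquad\text{on }U.
\end{equation}

The map $F=(g(\zeta_1)^k,\dots,g(\zeta_m)^k)$ satisfies the hypotheses of Lemma \ref{Ball}. Indeed, the $b_j$ span $\R^n$, so $F$ vanishes only at $0$. Also, $|F|\leq a<1$ confines each $\zeta_j$ to a compact subset of $D$. Define
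\[
\Phi:U\to\R^{2n},\qquad\Phi(x+iy)=\Big(x,\ y+\sum_jP_k(\zeta_j)\,b_j\Big).
\]
By \eqref{Area},
\[
\Phi^*\omega=\sum_idx_i\wedge dy_i+\sum_jd\xi_j\wedge dP_k(\zeta_j)=\omega_F .
\]
Suppose that $x+iy$ and $x+iy'$ have images $(x,p)$ and $(x,p')$. Since $P_k$ is increasing in $\eta$, we have $\langle p-p',y-y'\rangle\geq|y-y'|^2$. Therefore $\Phi$ is injective, and hence a symplectic embedding of $(U,\omega_F)$. Clearly $\Phi^{-1}(L_0)=\{x=0\}$.

It remains to locate $\Phi(\Omega)$, where $\Omega=\{|F|<1\}$. The inequalities $|\xi_j|<\pi/2$ give $x\in\frac\pi2\Int S_T$. Fix $\epsilon\in(0,\frac12)$. By Lemma \ref{Estimate} and \eqref{Bounded}, on $\Omega$ we have
\[
\sum_jP_k(\zeta_j)\leq\frac k{1-\epsilon}|F|^2+mC<\frac k{1-\epsilon}+mC .
\]
All the coefficients $P_k(\zeta_j)$ are positive, so the second component of $\Phi$ lies in $\big(\frac k{1-\epsilon}+mC+C'\big)T$. For large $k$ this set is contained in $\frac k{1-2\epsilon}\Int T$. Lemma \ref{Ball} now gives
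\[
\frac\pi2\cdot\frac k{1-2\epsilon}\;Gr(L_0;S_T\times T)\geq\pi k .
\]
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{Section}}\label{ProofSection}

We abbreviate $h=h_K$, $\ell=\ell_K$ and $\tau=\tau(K,L_0)$, and put
\[
\delta_0=\tfrac25\tau,\qquad S=\delta_0S_T .
\]
For a path $\gamma=(q(t),p(t))$ let $I(\gamma)=\int\langle q,\dot p\rangle\,dt$. Both $I$ and $\ell$ are additive under concatenation and invariant under translations in the $p$-direction. If the ends of $\gamma$ lie on $L_0$, integration by parts gives $I(\gamma)=A(\gamma)$, and therefore
\begin{equation}\label{Quadratic}
|I(\gamma)|\leq\frac{\ell(\gamma)^2}{4\tau}.
\end{equation}
Over $S$, this quadratic inequality improves to a linear one.

\begin{lemma}\label{Loop}
Let $\gamma$ be a polygonal path with $q(t)\in S$ for all $t$ and $q(0)=q(1)$. Then $|I(\gamma)|\leq\ell(\gamma)$.
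\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, for every $v\in\R^n$
\[
\min_{w\in\R^n}h(v,w)=\max_{u\in K\cap L_0}\omega\big(u,(v,0)\big)=\max_{p\in T}\big(-\langle p,v\rangle\big).
\]
So for each $v\in S$ we can fix a vector $z(v)=(v,w(v))$ with $h(z(v))\leq\delta_0$. Note that $S=-S$.

We may assume that $\gamma$ is not constant. Concatenate $N$ vertical translates of $\gamma$. Cut the resulting path into $m=\lceil N\ell(\gamma)/(2\delta_0)\rceil$ consecutive arcs, each with $\ell\leq2\delta_0$. Let $q_0,\dots,q_m=q_0$ be the base points of their ends.

For $1\leq i\leq m$ we define two paths starting at the origin. The path $\Gamma_i$ moves by the vector $z(q_{i-1})$, follows a vertical translate of the $i$-th arc, and then moves by $z(-q_i)$. The path $\Gamma_i'$ moves by $z(q_i)$ and then by $z(-q_i)$. Both end on $L_0$, and they satisfy $\ell(\Gamma_i)\leq4\delta_0$ and $\ell(\Gamma_i')\leq2\delta_0$.

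Up to vertical translations, the added segments of the $\Gamma_i$ are exactly the segments of the $\Gamma_i'$. Hence, by \eqref{Quadratic},
\[
N|I(\gamma)|=\Big|\sum_iI(\Gamma_i)-\sum_iI(\Gamma_i')\Big|\leq m\,\frac{16\delta_0^2+4\delta_0^2}{4\tau}=2m\delta_0 .
\]
Divide by $N$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Section}]
We use an action potential in the manner of Ma\~n\'e; compare \cite{CIPP98}. For $q\in S$ let
\[
\phi(q)=\inf\big(\ell(\gamma)-I(\gamma)\big),
\]
where the infimum is over polygonal paths whose projection to the base stays in $S$ and runs from $0$ to $q$. Append to such a path a segment with displacement $(-q,0)$ and apply Lemma \ref{Loop}. This gives $\phi(q)\geq-h(-q,0)$, so $\phi$ is finite.

Appending a segment with displacement $(v,w)$ instead gives
\begin{equation}\label{Sub}
\phi(q+v)-\phi(q)\leq h(v,w)-\langle q+\tfrac v2,w\rangle\qquad\text{for }q,\,q+v\in S,\ w\in\R^n .
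\end{equation}
The case $w=0$ shows that $\phi$ is Lipschitz. Let $q\in\Int S$ be a point where $\phi$ is differentiable. Replace $(v,w)$ by $(sv,sw)$ in \eqref{Sub}, divide by $s$ and let $s\downarrow0$. We obtain
\[
\omega\big((q,-\nabla\phi(q)),(v,w)\big)=\langle q,w\rangle+\langle\nabla\phi(q),v\rangle\leq h(v,w)
\]
for all $(v,w)$. This means that $(q,-\nabla\phi(q))\in K$, and it holds for almost every $q\in S$.

Finally, let $\varrho\geq0$ be a smooth even function with integral one and with support in $(\delta_0-\delta)\Int S_T$. Put $f=-\phi*\varrho$ on $\Int(\delta S_T)$. Since $\varrho$ is even and $K$ is convex,
\[
(q,\nabla f(q))=\int\big(q-v,-\nabla\phi(q-v)\big)\,\varrho(v)\,dv\in K .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Main}}\label{ProofMain}

\begin{proof}[Proof of Theorem \ref{Main}]
After an affine symplectic change of coordinates, $L=L_0$ and $0\in\Int K$. Let $T$, $\delta$ and $f$ be as in Proposition \ref{Section}. The shear
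\[
\Psi(q,p)=(q,p+\nabla f(q))=(q,\nabla f(q))+(0,p)
\]
is a symplectic embedding of $\Int(\delta S_T\times T)$, and $\Psi(q,p)\in L_0$ exactly when $q=0$. Its image is open and lies in $K+K=2K$. By Proposition \ref{Product},
\[
4\,Gr(L;K)=Gr(L;2K)\geq Gr(L_0;\delta S_T\times T)\geq2\delta .
\]
Letting $\delta\to\frac25\tau(K,L)$ gives the lower bound.

For the upper bound, choose a body $K'$ with smooth, positively curved boundary such that $K\subset K'\subset(1+\epsilon)K$. Theorem \ref{LRJL} and Lemma \ref{Chord} give
\[
Gr(L;K)\leq2\tau(K',L)\leq2(1+\epsilon)^2\tau(K,L),
\]
and $\epsilon>0$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{Linear}}\label{ProofLinear}

Since $Gr(K)\geq Gr(L;K)$, we only have to find Lagrangians without short chords. We use the following standard consequence of compactness, Helly's theorem and Farkas' lemma.

\begin{lemma}\label{Helly}
Let $\{a_\alpha\}$ be a family of affine functions on $\R^d$ such that finitely many of the sets $\{a_\alpha\geq0\}$ have bounded intersection. Then either all $a_\alpha$ are non-negative at a common point, or a combination of at most $d+1$ of them with positive coefficients is a negative constant.
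\end{lemma}

Below we use the identity $h_{K-u}(z)=h_K(z)-\omega(u,z)$, which shows that $h_{K-u}(z)$ is affine in $u$. We assume $0\in\Int K$.

\begin{lemma}\label{Translate}
Some translate $L$ of $L_0$ meets $\Int K$ and satisfies $\tau(K,L)\geq\ehz(K)/(n+1)$.
\end{lemma}

\begin{proof}
Put $t=\ehz(K)/(n+1)$. For each path $\gamma=(q,p)$ with ends on $L_0$, consider the affine function of $x\in\R^n$
\[
\begin{aligned}
a_\gamma(x)&=\ell_{K-(x,0)}(\gamma)-2\sqrt{t|A(\gamma)|}\\
&=\ell_K(\gamma)-\langle x,p(1)-p(0)\rangle-2\sqrt{t|A(\gamma)|}.
\end{aligned}
\]
For segments in $L_0$, the conditions $a_\gamma\geq0$ cut out the projection $Q$ of $K$ to the base. So Lemma \ref{Helly} applies.

Suppose that the second alternative holds. Since $a_{\mu\gamma}=\mu a_\gamma$ for $\mu>0$, there are at most $n+1$ paths $\gamma_j$ such that $\sum a_{\gamma_j}$ is a negative constant. Replacing $\gamma_j$ by $s\mapsto-\gamma_j(1-s)$ if necessary, we may assume $A(\gamma_j)\geq0$. The displacements of the $\gamma_j$ add up to zero. So suitable vertical translates of them form a loop $\gamma$, with $A(\gamma)=\sum A(\gamma_j)$ and
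\[
\ell_K(\gamma)<2\sum_j\sqrt{tA(\gamma_j)}\leq2\sqrt{t(n+1)A(\gamma)} .
\]
This contradicts \eqref{Clarke}.

Hence there is $x\in Q$ with $a_\gamma(x)\geq0$ for all $\gamma$. Suppose $x\in\partial Q$. Then $h_{K-(x,0)}(0,w)=0$ for some $w\neq0$. The path with successive displacements $(w,0)$, $(0,sw)$, $(-w,0)$ has area $s|w|^2$, while its length $\ell_{K-(x,0)}$ is independent of $s>0$. This is impossible, so $x\in\Int Q$. Therefore $L=\{q=x\}$ meets $\Int K$, and $\tau(K,L)\geq t$.
\end{proof}

\begin{lemma}\label{Center}
There is a point $u\in\Int K$ such that every affine Lagrangian subspace $L$ through $u$ satisfies $\tau(K,L)\geq c_Z(K)/(8(2n+1))$.
\end{lemma}

\begin{proof}
Let $W(Z)$ be the oscillation of $\omega(\cdot,Z)$ on $K$. If $\omega(Z,Z')\neq0$, then in suitable linear symplectic coordinates $K$ lies in the product of $\R^{2n-2}$ with a rectangle of area $W(Z)W(Z')/|\omega(Z,Z')|$. Thus, for all $Z,Z'$,
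\begin{equation}\label{Rectangle}
c_Z(K)\,|\omega(Z,Z')|\leq W(Z)\,W(Z').
\end{equation}

Put $t=c_Z(K)/(8(2n+1))$. For $z,z'\in\R^{2n}$, consider the affine function of $u\in\R^{2n}$
\[
a_{z,z'}(u)=h_{K-u}(z)+h_{K-u}(z')-2\sqrt{t|\omega(z,z')|}.
\]
The conditions $a_{z,0}\geq0$ cut out $K$, so Lemma \ref{Helly} applies.

Suppose that the second alternative holds. We absorb the coefficients into the vectors, and exchange $z$ and $z'$ where necessary. This gives at most $2n+1$ pairs $(z_j,z_j')$ with $\omega_j:=\omega(z_j,z_j')\geq0$ such that
\[
\sum_j(z_j+z_j')=0,\qquad M:=\sum_j\big(h_K(z_j)+h_K(z_j')\big)<2\sum_j\sqrt{t\omega_j}.
\]
In particular,
\begin{equation}\label{Msquare}
M^2<4t(2n+1)\sum_j\omega_j=\tfrac12\,c_Z(K)\sum_j\omega_j .
\end{equation}
The functions $h_K(z_j)-\omega(\cdot,z_j)$ and $h_K(z_j')-\omega(\cdot,z_j')$ are non-negative on $K$, and their total sum is the constant $M$. So any signed sum of them takes values in $[-M,M]$ on $K$. Consequently, for all signs $\epsilon_j=\pm1$, the vectors
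\[
Z_\pm=\sum_j\epsilon_j(z_j\pm z_j')
\]
satisfy $W(Z_\pm)\leq2M$. The average of $\omega(Z_-,Z_+)$ over all choices of signs is $2\sum\omega_j$. Now \eqref{Rectangle} gives $2c_Z(K)\sum\omega_j\leq4M^2$, which contradicts \eqref{Msquare}.

Hence there is $u\in K$ with $a_{z,z'}(u)\geq0$ for all $z,z'$. Apply this to the pairs $(sz,z'/s)$ and take the infimum over $s>0$. We get
\[
t\,|\omega(z,z')|\leq h_{K-u}(z)\,h_{K-u}(z').
\]
In particular $h_{K-u}(z)>0$ for $z\neq0$, so $u\in\Int K$. Moreover, every path $\gamma$ satisfies
\[
|A(\gamma)|=\frac12\Big|\iint_{s<s'}\omega(\dot\gamma(s),\dot\gamma(s'))\,ds\,ds'\Big|\leq\frac{\ell_{K-u}(\gamma)^2}{4t}.
\]
So $\tau(K,L)\geq t$ for every $L$ through $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Linear}]
By Theorem \ref{Main}, $5\,Gr(K)\geq\tau(K,L)$ for every affine Lagrangian subspace $L$ meeting $\Int K$. The first inequality follows from Lemma \ref{Translate}, and the second from Lemma \ref{Center}.
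\end{proof}

\end{document}
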